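\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\hy}{{\mathcal H}_3}
\newcommand{\OO}{\mathcal O}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\res}{\mathrm{res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The non-splitting of Harder's mixed motives]{The non-splitting of Harder's mixed motives \\ in the cohomology of local systems \\ on the moduli of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every cuspidal eigenform $f$ of level one and weight $2a+4$ with $a$ odd, we prove Harder's conjecture that the extension of the motive of $f$ by a Tate motive in $H^3_c(\A_2,\VV_{a,a})$ does not split. We show this for the $3$-, $5$- and $7$-adic realizations, using overconvergent Siegel modular forms. It follows that the cohomology of most local systems of even weight on the moduli space of genus $3$ hyperelliptic curves is not semisimple.
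\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\A_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$. The first cohomology of the universal family is a symplectic local system $\VV$ of rank $2g$, and every partition $\lambda$ with at most $g$ parts singles out an irreducible summand $\VV_\lambda$ of $\VV^{\otimes|\lambda|}$. We keep the same notation for its pull-back to the moduli space $\mathcal H_g$ of hyperelliptic curves. In genus $2$ this is the open substack $\M_2$ of $\A_2$.

Faber and van der Geer \cite{FG} in genus $2$, and Bini and van der Geer \cite{BG} for $\hy$, approached the motives in the cohomology of $\VV_\lambda$ through Euler characteristics. For $\A_2$ the simple constituents are now known in every degree, by work of Harder \cite{Ha2} and Petersen \cite{Pe1}. This leaves open how the constituents are glued together.

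The basic case is the following. Let $a$ be an odd positive integer, let $f=\sum c_nq^n$ be a normalized cuspidal eigenform of weight $2a+4$ for $\mathrm{SL}(2,\ZZ)$, and let $\rho_f$ be its Galois representation, with coefficients in a $p$-adic field $L$. The Saito--Kurokawa lift of $f$ is a Siegel cusp form $F$ of weight $a+3$ with Hecke eigenvalues
$$
\mu_\ell=c_\ell+\ell^{a+1}+\ell^{a+2}.
$$
By \cite{Ha2,Pe1}, the corresponding generalized eigenspace $M_f$ in $H^3_c(\A_2,\VV_{a,a})$ is an extension
\begin{equation}
\label{harder}
0\longrightarrow L(-a-1)\longrightarrow M_f\longrightarrow \rho_f\longrightarrow 0 .
\end{equation}
Harder conjectured in 1993 that this extension is non-trivial; see \cite[pp.~81--82]{Ha1} and \cite[Remark 2.3]{Pe1}. (This is not his conjecture on congruences.) The functional equation forces the $L$-function of $f$ to vanish at its centre, and \eqref{harder} should be the mixed motive which the conjectures of Beilinson and Bloch then predict.

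In this paper we prove the conjecture for all $f$. More precisely, we show in Theorem \ref{main} that \emph{for $p=3,5,7$ the sequence \eqref{harder} does not split, even after restriction to a decomposition group at $p$}. For any other odd prime the same holds as soon as the strict Selmer group of $\rho_f(a+2)$ vanishes. In Section \ref{sec:curves} we deduce that $H^5_c(\hy,\VV_\lambda)$ is not semisimple whenever $|\lambda|$ is even, $\lambda_1>\lambda_2>\lambda_3$ and $\lambda_2\geq 7$. We also obtain, for each eigenform $f$, an independent homologically trivial tautological class on $\Mb_{2,2a}$.

We know of no published proof of any case of the conjecture. The first case, $a=7$, is discussed in \cite{CKP}, where it is related to a cycle on $\Mb_{2,14}$; the authors mention two computational arguments at $p=19$ which they had not verified. For ordinary $f$, Skinner and Urban \cite{SU} constructed a non-zero Selmer class by deforming $F$ (see also \cite{BB}), but their class is not tied to the extension \eqref{harder}.

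The proof has three steps. First, a splitting at $p$ makes a certain $p$-stabilization of $F$ exact in de Rham cohomology near the ordinary locus. This yields an overconvergent cuspidal eigenform $G$ of weight $\mathrm{Sym}^{2a+2}\otimes\det^{1-a}$. Second, we deform $G$, rather than $F$, and obtain a non-zero global cohomology class of $\rho_f(a+2)$ which is trivial at $p$. Third, there is no such class for $p=3,5,7$, because these primes are regular and $\rho_f$ is residually reducible.

The first step is modelled on the companion forms of Coleman \cite{Co1} and Breuil--Emerton \cite{BE} for modular curves, and uses the cuspidal de Rham complex as in \cite{TX}. The second combines Ribet's lattice argument \cite{Ri} with Kisin's continuation of crystalline periods \cite{Ki}, as in \cite{BC1,SU}.

Throughout, $p$ is an odd prime and $\ell$ is a prime not dividing $2p$. The field $L$ is a finite extension of $\QQ_p$ with a fixed embedding of the Hecke field of $f$; we enlarge it freely. We write $\Gamma$ for the Galois group of the maximal extension of $\QQ$ unramified outside $p$ and $\infty$, and $\Gamma_p$ for the absolute Galois group of $\QQ_p$. Frobenius elements are geometric. Thus $L(-1)$ has Hodge--Tate weight $1$, and $\varphi=p$ on $\Dc(L(-1))$.

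\section{Overconvergent Siegel modular forms}
\label{sec:forms}

Let $X$ be a smooth projective toroidal compactification over $\ZZ_p$ of the moduli space of principally polarized abelian surfaces with full level $4$ structure, chosen so that $\mathrm{GSp}(4,\ZZ/4)$ acts on it \cite{FC}. The level is only auxiliary. In all spaces of sections and cohomology groups we tacitly take invariants under this finite group and extend scalars to $L$. Let $D$ be the boundary divisor and $\pi:X\to X^*$ the map to the Satake compactification.

\textbf{Cusp forms.} Let $\EE$ be the Hodge bundle and put $\EE_{j,k}=\mathrm{Sym}^j\EE\otimes(\det\EE)^k$. Then $S_{j,k}=H^0(X,\EE_{j,k}(-D))$ is the space of cusp forms of level one and weight $(j,k)$. Since $\det\EE$ is ample on $X^*$, some power of the Hasse invariant lifts to a $p$-integral form $h$ of level one and weight $w>0$. Its Fourier expansion is congruent to $1$ modulo $p$.

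For a small rational number $v>0$, let $X(v)$ and $X^*(v)$ be the rigid analytic loci where $|h|\geq|p|^v$, and put
$$
S_{j,k}(v)=H^0\bigl(X(v),\EE_{j,k}(-D)\bigr).
$$
This is a Banach space. Its elements are determined by their Fourier expansions $\sum A(\xi)q^\xi$, where $\xi$ runs over the positive definite half-integral matrices of size two.

The space $X^*(v)$ is the intersection of the affine variety $\{h\neq0\}\subset X^*$, suitably embedded, with a closed polydisc. It is therefore affinoid, and algebraic sections of a coherent sheaf are dense among the analytic sections on it. In particular,
\begin{equation}
\label{dense}
\bigcup_{m\geq0}h^{-m}S_{j,k+mw}\quad\text{is dense in}\quad S_{j,k}(v).
\end{equation}
Moreover $R^i\pi_*\EE_{j,k}(-D)=0$ for $i>0$; see \cite{La}, and also \cite[\S8.2]{AIP}. Hence
\begin{equation}
\label{acyclic}
H^i\bigl(X(v),\EE_{j,k}(-D)\bigr)=0\qquad\text{for } i>0.
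\end{equation}

\textbf{Hecke operators.} We normalize the Hecke operator $T_\ell$ by
$$
T_\ell\,G=\ell^{-3}\,\mathrm{Tr}\bigl(G(\tau/\ell)\bigr),
$$
where the trace is taken from the Siegel congruence subgroup $\Gamma^0(\ell)$ to $\mathrm{Sp}(4,\ZZ)$. The underlying correspondence preserves $X^*(v)$, and $T_\ell$ acts on $S_{j,k}(v)$ with norm at most $1$ for the supremum norm. We have $T_\ell F=\mu_\ell F$.

For small $v$, division by the canonical subgroup defines a finite map
$$
\phi:X(v/p)\longrightarrow X(v).
$$
It extends over the boundary because it multiplies the degeneration data by $p$, and so respects the cone decomposition. Pull-back and trace along $\phi$ give continuous operators $V:S_{j,k}(v)\to S_{j,k}(v/p)$ and $U:S_{j,k}(v/p)\to S_{j,k}(v)$ with
$$
V\sum A(\xi)q^\xi=\sum A(\xi)q^{p\xi},\qquad U\sum A(\xi)q^\xi=\sum A(p\xi)q^\xi .
$$
The restriction from $X(v)$ to $X(v/p)$ is compact, so $U$ is a compact operator on $S_{j,k}(v)$. It commutes with the $T_\ell$. For these facts see \cite[\S6]{AIP}, \cite{MT} and \cite{PS}.

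\textbf{The de Rham complex.} Let $\mathcal V$ be the canonical extension to $X$ of the flat bundle attached to $\VV_{a,a}$, and let
$$
\DR=\mathcal V\otimes\Omega^\bullet_X(\log D)(-D).
$$
The last step of its Hodge filtration is $\Fil^{2a+3}\DR=\EE_{0,a+3}(-D)$, placed in degree $3$. By \cite[Ch.~VI, \S5]{FC}, in characteristic zero $\DR$ contains the dual BGG complex
$$
\EE_{0,-a}(-D)\to\EE_{2a+2,-a}(-D)\to\EE_{2a+2,1-a}(-D)\stackrel{\Theta}{\to}\EE_{0,a+3}(-D),
$$
and the inclusion is a filtered quasi-isomorphism. The maps in this complex come from $\mathrm{Sp}(4,\mathbb R)$-equivariant differential operators on the Siegel upper half space.

\begin{proposition}
\label{theta}
For small $v$ we have
$$
\mathbb H^3(X(v),\DR)=S_{0,a+3}(v)\big/\,\Theta\,S_{2a+2,1-a}(v).
$$
Moreover, $U\Theta=p^{a+1}\Theta U$ and $T_\ell\Theta=\ell^{a+1}\Theta T_\ell$.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{acyclic}. Since $\Theta$ commutes with translations, it has constant coefficients. The map $\tau\mapsto t^2\tau$ has automorphy factor $t^{j+2k}$ in weight $(j,k)$. This is $t^4$ on the source of $\Theta$ and $t^{2a+6}$ on its target, so $\Theta$ is homogeneous of order $a+1$. Thus $\Theta$ acts on the $\xi$-th Fourier coefficient through a homogeneous polynomial of degree $a+1$ in $\xi$, which gives the relation with $U$. Also $\Theta$ commutes with the trace and
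$$
\Theta\bigl(G(\tau/\ell)\bigr)=\ell^{-a-1}(\Theta G)(\tau/\ell),
$$
which gives the relation with $T_\ell$. These formulas pass from meromorphic forms to overconvergent ones by \eqref{dense}.
\end{proof}

\textbf{The Saito--Kurokawa lift.} Put $P(t)=t^2-c_pt+p^{2a+3}$.

\begin{proposition}
\label{critical}
The form $F_1=P(U)F$ is non-zero and satisfies $UF_1=p^{a+2}F_1$.
\end{proposition}

\begin{proof}
Let $e(\xi)$ be the content of $\xi$ and put $n(\xi)=4\det\xi$. By \cite[\S\S4--6]{EZ}, the Fourier coefficients of $F$ are
$$
A(\xi)=\sum_{d\mid e(\xi)}d^{a+2}\,b\bigl(n(\xi)/d^2\bigr).
$$
Here $b$ is a non-zero function supported on the positive integers $n\equiv0,3\pmod 4$, and for such $n$ it satisfies
\begin{equation}
\label{kohnen}
b(p^2n)+\Bigl(\frac{-n}{p}\Bigr)p^{a+1}b(n)+p^{2a+3}b(n/p^2)=c_p\,b(n).
\end{equation}
The coefficient of $(U-p^{a+2})F$ at $p^i\xi$ is
$$
\sum_{d\mid e(\xi),\ p\nmid d}d^{a+2}\,b\bigl(p^{2i+2}n(\xi)/d^2\bigr).
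$$
Hence \eqref{kohnen} with $n=p^4n(\xi)/d^2$ shows that $P(U)(U-p^{a+2})F=0$.

Now take the least $n$ with $b(n)\neq0$ and a primitive $\xi$ with $n(\xi)=n$. Write $b_i=b(p^{2i}n)$. The coefficient of $F_1$ at $\xi$ is
$$
(b_2-c_pb_1+p^{2a+3}b_0)+p^{a+2}(b_1-c_pb_0+p^{a+2}b_0).
$$
By \eqref{kohnen} this equals $p^{2a+3}\bigl(p-(\frac{-n}{p})\bigr)b_0$, which is not zero.
\end{proof}

\section{The companion form}
\label{sec:companion}

The group $H_{\mathrm{dR}}=\mathbb H^3(X,\DR)$ is the log crystalline cohomology of $X\otimes\FF_p$ with coefficients in $\mathcal V(-D)$, so it carries a Frobenius $\varphi$. By Faltings' comparison theorem (\cite{Fa}, \cite[Ch.~VI, \S6]{FC}), the representation $H^3_c(\A_2,\VV_{a,a})$ is crystalline at $p$, and there is an isomorphism
\begin{equation}
\label{comparison}
\Dc\bigl(H^3_c(\A_2,\VV_{a,a})\bigr)\cong H_{\mathrm{dR}}
\end{equation}
which respects Frobenius, the Hodge filtration and the operators $T_\ell$. Let $\res_v$ be the restriction map from $H_{\mathrm{dR}}$ to $\mathbb H^3(X(v),\DR)$.

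The isogeny with kernel the canonical subgroup induces a horizontal map $\phi^*\mathcal V\to\mathcal V$. Together with the inclusion $\phi^*\OO(-D)=\OO(-pD)\subset\OO(-D)$, it gives a map
$$
\phi^*:\mathbb H^3(X(v),\DR)\longrightarrow\mathbb H^3(X(v/p),\DR).
$$

\begin{proposition}
\label{frobenius}
For small $v$ we have $\res_{v/p}\circ\varphi=\phi^*\circ\res_v$. On $S_{0,a+3}(v)$ the map $\phi^*$ is given by $p^{2a+3}V$.
\end{proposition}

\begin{proof}
Let $\mathfrak X$ be the $p$-adic completion of $X$. For $v$ small and $L$ large, $X(v/p)$ has a formal model $\mathfrak Y$ over $\OO_L$ on which the inclusion and $\phi$ extend to morphisms of log formal schemes $\iota,\phi:\mathfrak Y\to\mathfrak X$, and on which the canonical subgroup agrees modulo $p^{3/4}$ with the kernel of Frobenius; see \cite[\S III.2]{Sz} and, for the boundary, \cite{PS}. So modulo $p^{3/4}$ we have $\phi=\mathrm{Fr}\circ\iota$, where $\mathrm{Fr}$ is the Frobenius of $X\otimes\FF_p$, and the canonical isogeny is the relative Frobenius.

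Since $3/4>1/(p-1)$, the ideal generated by $p^{3/4}$ has divided powers. Hence any morphism $g$ from $\mathfrak Y\bmod p^{3/4}$ to $X\otimes\FF_p$ induces a map from the log crystalline cohomology of a crystal $\mathcal C$ to the log de Rham cohomology of $g^*\mathcal C$ on $\mathfrak Y$. These maps are compatible with composition, and they agree with the pull-back of differential forms along any lift of $g$. This is the functoriality of crystalline cohomology \cite[\S\S5--6]{Ka}: two local lifts are connected by the Taylor series homotopy, which converges because of the divided powers.

We apply this to $\mathcal V(-D)$ and to $g=\mathrm{Fr}\circ\iota$, which has the lift $\phi$. The Frobenius structure of $\mathcal V$ is induced by the relative Frobenius of the universal family. Its value on $\mathfrak Y$ is therefore the map induced by the canonical isogeny. The Frobenius structure of $\OO(-D)$ is the inclusion above. This proves the first statement.

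At a zero-dimensional cusp, an element of $S_{0,a+3}(v)$ is the form
$$
\sum A(\xi)q^\xi\ \frac{dq_{11}}{q_{11}}\wedge\frac{dq_{12}}{q_{12}}\wedge\frac{dq_{22}}{q_{22}}\otimes\Bigl(\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}\Bigr)^{a}.
$$
The map $\phi$ and the isogeny raise the $q_{ij}$ and the $z_i$ to the $p$-th power, whence the second statement.
\end{proof}

We call a non-zero element $G\in S_{2a+2,1-a}(v)$ a \emph{companion} of $F$ if
$$
UG=pG\qquad\text{and}\qquad T_\ell\,G=\ell^{-a-1}\mu_\ell\,G\quad\text{for all }\ell .
$$

\begin{proposition}
\label{companion}
If \eqref{harder} splits over $\Gamma_p$, then $F$ has a companion for all small $v$.
\end{proposition}

\begin{proof}
Under \eqref{comparison}, the class of $F$ lies in $\Fil^{2a+3}\Dc(M_f)$. A splitting gives a decomposition of filtered $\varphi$-modules
$$
\Dc(M_f)=\Dc\bigl(L(-a-1)\bigr)\oplus\Dc(\rho_f),
$$
and $\Fil^{2a+3}$ lies in the second summand because $2a+3>a+1$. On that summand $\varphi$ has characteristic polynomial $P$, by \cite{Sc}. Hence $P(\varphi)$ kills the class of $F$. By Propositions \ref{theta} and \ref{frobenius}, it follows that
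$$
F-c_pVF+p^{2a+3}V^2F\ \in\ \Theta S,\qquad\text{where } S=S_{2a+2,1-a}(v),
$$
for all small $v$. We apply $U^2$ and use $UV=1$. This gives $F_1=\Theta G_0$ for some $G_0\in S$.

The kernel $K$ of $\Theta$ on $S$ is closed and stable under $U$ and the $T_\ell$. By Propositions \ref{theta} and \ref{critical}, the image of $G_0$ in $S/K$ is a non-zero eigenvector with the eigenvalues required of a companion.

By Riesz theory \cite{Se1} we can write $S=N\oplus N'$, where $N$ has finite dimension and $U-p$ is nilpotent on $N$ and bijective on $N'$. The projector onto $N$ is a limit of polynomials in $U$, so it preserves $K$ and commutes with the $T_\ell$. Thus
$$
S/K=N/(N\cap K)\oplus N'/(N'\cap K).
$$
On the second summand $U-p$ is surjective, and hence injective because $U$ is compact. So the image of $G_0$ lies in the first summand. A system of eigenvalues which occurs in a quotient of the finite-dimensional space $N$ occurs in $N$ itself.
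\end{proof}

\section{The deformation of a companion}
\label{sec:family}

We now move a companion in a family by twisting with powers of $h$, following Coleman \cite{Co2}; see \cite{MT} for Siegel modular forms. We give the construction because we need the classical members to have level one.

\textbf{Classical forms.} Let $H\in S_{j,k}$ be an eigenform for all Hecke operators, with $j>0$ even and $k\geq4$. Let $Q_H$ be its monic spinor Hecke polynomial at $p$, of degree four. Then
\begin{equation}
\label{andrianov}
Q_H(U)H=0.
\end{equation}
Indeed, the local representation of $H$ at $p$ is a subquotient of an unramified principal series. The invariants of the latter under the Siegel parahoric subgroup have dimension four, and $U$ acts on them with characteristic polynomial $Q_H$.

There is a four-dimensional representation $\rho_H$ of $\Gamma$ whose trace at the Frobenius of $\ell$ is the eigenvalue of $T_\ell$ on $H$. It is pure of weight $j+2k-3$. It is crystalline at $p$ with Hodge--Tate weights
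\begin{equation}
\label{weights}
0,\quad k-2,\quad j+k-1,\quad j+2k-3,
\end{equation}
and $\varphi$ has characteristic polynomial $Q_H$. For this see \cite{We} and \cite{Ur}; at level one and for $j>0$ the form $H$ is neither a Saito--Kurokawa lift nor endoscopic \cite[\S4]{Pe1}. A crystalline character of $\Gamma$ is a power of the cyclotomic character and has even weight. Therefore $\rho_H$ has no constituent of dimension one.

\begin{proposition}
\label{family}
Let $j>0$ be even, let $k\in\ZZ$ and let $v$ be small. Let $G\in S_{j,k}(v)$ be an eigenform for $U$ and the $T_\ell$ with $UG\neq0$. Then there are a smooth connected affinoid curve $C$, a finite surjective map $s$ from $C$ to a closed disc around $0$, a point $x\in C$ above $0$, a unit $u\in\OO(C)$ and power-bounded functions $t_\ell\in\OO(C)$ with the following properties.
\begin{enumerate}
\item The eigenvalues of $U$ and $T_\ell$ on $G$ are $u(x)$ and $t_\ell(x)$.
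\item If $s(z)$ is a sufficiently large integer, then there is an eigenform $H_z\in S_{j,k+s(z)w}$ with $T_\ell H_z=t_\ell(z)H_z$ and $Q_{H_z}(u(z))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S=S_{j,k}(v)$. For an integer $s\geq0$, multiplication by $h^s$ identifies $S$ with $S_{j,k+sw}(v)$. The operators $U$ and $T_\ell$ of weight $(j,k+sw)$ then become
\begin{equation}
\label{twisted}
G'\mapsto U\bigl(\varepsilon_p^{\,s}\,G'\bigr),\qquad
G'\mapsto\ell^{-3}\,\mathrm{Tr}\bigl(\varepsilon_\ell^{\,s}\,G'(\tau/\ell)\bigr),
\end{equation}
where $\varepsilon_p=h/Vh$ and $\varepsilon_\ell=h(\tau/\ell)/h(\tau)$.

By the $q$-expansion principle, $h(\tau/\ell)-h(\tau)$ is divisible by $p$. Hence $|\varepsilon_\ell-1|\leq|p|^{1-v}$ above $X(v)$, for all $\ell$. In the same way $|\varepsilon_p-1|\leq|p|$ on the ordinary locus, and so $|\varepsilon_p-1|\leq|p|^{3/4}$ on $X(v/p)$ for small $v$. The series $\exp(s\log\varepsilon)$ therefore converge for $|s|\leq1$, and \eqref{twisted} defines operators $\mathbf U$ and $\mathbf T_\ell$ on $S\,\widehat\otimes\,L\langle s\rangle$. They commute, since they do so at the positive integers. The operator $\mathbf U$ is compact, and the $\mathbf T_\ell$ have norm at most $1$.

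By Riesz theory in families \cite{Co2,Bu}, there is a disc $\mathcal B$ around $0$ and a finite free direct summand $\mathcal N$ of $S\,\widehat\otimes\,\OO(\mathcal B)$ on which $\mathbf U$ is invertible, and whose fibre $\mathcal N_0$ contains $G$. The projector $e$ onto $\mathcal N$ is a limit of polynomials in $\mathbf U$. The algebra generated by $\mathbf U$ and the $\mathbf T_\ell$ on $\mathcal N$ is finite and torsion-free over $\OO(\mathcal B)$, and $G$ defines a point of its spectrum. Let $C$ be the normalization of an irreducible component through this point, let $x$ lie above the point, and let $u$ and $t_\ell$ be the images of the operators. This gives (1). For every $z\in C$, the values $u(z)$ and $t_\ell(z)$ form a system of eigenvalues in the fibre $\mathcal N_{s(z)}$.

By \eqref{dense}, there are an integer $m$ and finitely many elements of $h^{-m}S_{j,k+mw}$ whose images under $e$ span $\mathcal N_0$. After shrinking $\mathcal B$ they generate $\mathcal N$. For an integer $s\geq m$ in $\mathcal B$ these elements also lie in $h^{-s}S_{j,k+sw}$. Consequently
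$$
\mathcal N_s\otimes\overline L=\sum_H\ \overline L[\mathbf U]\cdot e(h^{-s}H),
$$
where $H$ runs over a basis of eigenforms of $S_{j,k+sw}\otimes\overline L$ and the operators are specialized at $s$. On the term indexed by $H$, the $\mathbf T_\ell$ act by the eigenvalues of $H$, and $Q_H(\mathbf U)=0$ by \eqref{andrianov}. Every system of eigenvalues in the sum occurs in one of the terms, which proves (2).
\end{proof}

Let $Z$ be the set of points as in (2). The connected components through $x$ of the preimages of small discs form a basis of neighbourhoods of $x$. Each of them surjects onto its disc, so it contains infinitely many points $z\in Z$ with $s(z)$ beyond any given bound. We may thus shrink $C$, or replace it by a finite normal cover, without losing any of the properties above.

\textbf{Crystalline periods.} We use the following theorem of Kisin \cite[Corollary 5.16]{Ki}; see also \cite[Theorem 3.3.3]{BC2}. Let $C$ be a reduced affinoid, let $x\in C$, and let $u\in\OO(C)$ be a unit. Let $\mathcal L$ be a finite free $\OO(C)$-module with a continuous action of $\Gamma_p$. Consider the points $z$ at which $\mathcal L_z$ is crystalline, has Frobenius eigenvalue $u(z)$, and has one Hodge--Tate weight equal to $0$ and all others greater than $n$. Suppose that for every $n$ these points are Zariski dense in each member of a basis of neighbourhoods of $x$. Then
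\begin{equation}
\label{kisin}
\bigl(B^+_{\mathrm{cris}}\otimes\mathcal L_x\bigr)^{\Gamma_p,\ \varphi=u(x)}\neq0 .
\end{equation}
What matters for us is that such a period lies in $\Fil^0\Dc(\mathcal L_x)$.

\begin{proposition}
\label{selmer}
If $F$ has a companion, then the restriction map
\begin{equation}
\label{loc}
H^1\bigl(\Gamma,\rho_f(a+2)\bigr)\longrightarrow H^1\bigl(\Gamma_p,\rho_f(a+2)\bigr)
\end{equation}
is not injective.
\end{proposition}

\begin{proof}
We apply Proposition \ref{family} to the companion, so that $u(x)=p$. Restriction to a strictly smaller disc is a compact operator. After shrinking, the power-bounded functions $t_\ell$ therefore lie in a compact subring of $\OO(C)$. This subring embeds as a closed subring in the product of the residue fields at the points of $Z$. By Chebotarev's theorem, the traces of the $\rho_{H_z}$ are then the values of a continuous pseudo-character $t:\Gamma\to\OO(C)$ of dimension four. Since $t_\ell(x)=\ell^{-a-1}c_\ell+1+\ell$, its value at $x$ is the trace of
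$$
\rho_f(a+1)\oplus L\oplus L(-1).
$$
We list the local invariants of these three constituents in Table 1. The last column gives the complex absolute value of the eigenvalues of $\varphi$.
$$
\begin{array}{|c|c|c|}
\hline
\text{constituent}&\text{Hodge--Tate weights}&|\varphi|\\
\hline
\rho_f(a+1)&-a-1,\ \ a+2&\sqrt p\\
L&0&1\\
L(-1)&1&p\\
\hline
\end{array}
$$
\centerline{{\sc Table 1:} The Constituents at $x$}
\smallskip

After passing to a finite cover of $C$, the pseudo-character $t$ is the trace of a sum of absolutely irreducible representations $\sigma_i$ over the fraction field of $\OO(C)$; see \cite{Ta}. The trace form is non-degenerate on the algebra spanned by $\Gamma$ in $\bigoplus\sigma_i$. So all matrix entries are linear combinations of finitely many functions $g\mapsto t(gg')$. It follows that each $\sigma_i$ contains a stable $\OO(C)$-lattice, and that $\Gamma$ acts continuously on any such lattice. Let $\sigma_1$ be the summand whose reduction at $x$ contains $L(-1)$. Its dimension is at least two, since the $\rho_{H_z}$ have no constituent of dimension one.

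We can choose the lattice $\mathcal L_1\subset\sigma_1$ so that $L(-1)$ is the only simple quotient of its fibre at $x$. Indeed, let $\widehat\OO$ be the completed local ring at $x$. The image of $\widehat\OO[\Gamma]$ in the completion $\widehat\sigma_1$ is a finite $\widehat\OO$-algebra, so $L(-1)$ has a projective cover over it. This cover has a non-zero map to $\widehat\sigma_1$. The image is a lattice, by absolute irreducibility, and it has the required property. We use it to modify a given stable lattice at the single point $x$.

Choose stable lattices in the other $\sigma_i$, let $\mathcal L$ be the sum of all these lattices, and shrink $C$ so that $\mathcal L$ is free. By the choice of $\mathcal L_1$, the fibre $\mathcal L_x$ has a quotient $W$ which is a \emph{non-split} extension of representations of $\Gamma$,
\begin{equation}
\label{ribet}
0\longrightarrow W'\longrightarrow W\longrightarrow L(-1)\longrightarrow0,
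\end{equation}
with $W'=L$ or $W'=\rho_f(a+1)$.

By Proposition \ref{family} and \eqref{weights}, Kisin's theorem applies to $\mathcal L$. So \eqref{kisin} gives a non-zero vector in $\Fil^0\Dc(\mathcal L_x)$ on which $\varphi=p$. By Table 1 and the left exactness of $\Dc$, the kernel of $\mathcal L_x\to L(-1)$ has no such eigenvector. Hence its image
$$
d\in\Fil^0\Dc(W)^{\varphi=p}
$$
maps to a non-zero element of $\Dc(L(-1))$. In particular, $W$ is crystalline.

Suppose that $W'=L$. By Kummer theory, the class of \eqref{ribet} is a non-zero element of $H^1(\Gamma,L(1))=\ZZ[1/p]^\times\otimes L$. This line is spanned by the class of $p$, which is not crystalline. So this case does not occur.

Thus $W'=\rho_f(a+1)$. By Table 1, $0$ is not a Hodge--Tate weight of $W$, so $\Fil^0\Dc(W)=\Fil^1\Dc(W)$. Therefore
$$
d\in\Fil^1\Dc(W)^{\varphi=p}=W(1)^{\Gamma_p},
$$
and $d$ splits \eqref{ribet} over $\Gamma_p$. The class of \eqref{ribet} is then a non-zero element of the kernel of \eqref{loc}.
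\end{proof}

\section{The non-splitting of $M_f$}
\label{sec:main}

The kernel of \eqref{loc} is the strict Selmer group of $\rho_f(a+2)$. It remains to find primes at which it vanishes for every $f$.

\begin{proposition}
\label{regular}
Suppose that $p$ is a regular prime and that the reduction of $\rho_f$ is reducible. Then \eqref{loc} is injective and its source has dimension one. The hypothesis holds for all $f$ if $p=3$, $5$ or $7$.
\end{proposition}

\begin{proof}
The constituents of the reduction are characters of $\Gamma$ of order prime to $p$, so they are powers of the cyclotomic character modulo $p$. Put $R=\ZZ[\zeta_p,1/p]$, with $\zeta_p$ a primitive $p$-th root of unity. For every $i$, the group $H^2(\Gamma,\FF_p(i))$ injects into $H^2(R,\FF_p(1))$, which is an extension of $\mathrm{Br}(R)[p]$ by $\mathrm{Pic}(R)/p$. The Brauer group vanishes because $\QQ(\zeta_p)$ has a single place above $p$ and no real place. The second group vanishes because $p$ is regular.

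Since $\Gamma$ has $p$-cohomological dimension two, Nakayama's lemma applied to a stable lattice gives $H^2(\Gamma,\rho_f(a+2))=0$. The representation $\rho_f(a+2)$ is its own Tate dual. By Poitou--Tate duality \cite[Ch.~VIII]{NSW}, the kernel of \eqref{loc} is thus dual to a subspace of this $H^2$, and it vanishes. As $\rho_f$ is odd and irreducible, the global Euler characteristic formula gives $\dim H^1(\Gamma,\rho_f(a+2))=1$.

Finally, the primes $3$, $5$ and $7$ are regular. Modulo these primes every system of Hecke eigenvalues of level one has the form $\ell\mapsto\ell^m+\ell^n$, by \cite{Se2}, so the reduction of $\rho_f$ is reducible.
\end{proof}

The representation $M_f$ is unramified outside $p$ and crystalline at $p$. Dualizing and twisting \eqref{harder}, we get an extension
\begin{equation}
\label{dual}
0\longrightarrow\rho_f(a+2)\longrightarrow M_f^\vee(-a-1)\longrightarrow L\longrightarrow0 .
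\end{equation}
By Poincar\'e duality it is a direct summand of $H^3(\A_2,\VV_{a,a})(a+2)$. Its class $\kappa_f$ lies in the Bloch--Kato Selmer group of $\rho_f(a+2)$.

\begin{theorem}
\label{main}
Let $a$ be odd and let $f$ be a cuspidal eigenform of weight $2a+4$ for $\mathrm{SL}(2,\ZZ)$.
\begin{enumerate}
\item For $p=3,5,7$, and for every embedding of the Hecke field of $f$ in $\overline\QQ_p$, the extension
$$
0\longrightarrow L(-a-1)\longrightarrow M_f\longrightarrow\rho_f\longrightarrow0
$$
does not split, even over $\Gamma_p$. Its class $\kappa_f$ spans the Bloch--Kato Selmer group of $\rho_f(a+2)$.
\item For any odd prime $p$ for which \eqref{loc} is injective, the extension does not split over $\Gamma_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
A splitting over $\Gamma_p$ gives a companion by Proposition \ref{companion}, and then \eqref{loc} is not injective by Proposition \ref{selmer}. This proves (2). Part (1) follows from (2) and Proposition \ref{regular}, because the Selmer group contains $\kappa_f\neq0$ and lies in a space of dimension one.
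\end{proof}

A splitting of the mixed motive would split all its realizations, so this proves Harder's conjecture in level one. The argument does not decide whether the mixed Hodge structure on $M_f$ splits, and for a general prime $p$ it gives only the criterion in (2).

\section{Some remarks on moduli of curves}
\label{sec:curves}

In this section $p$ is $3$, $5$ or $7$, and all cohomology has coefficients in $L$.

\textbf{Hyperelliptic curves.} The complement of $\M_2$ in $\A_2$ is the symmetric square of $\A_1$. The pull-back of $\VV_{a,a}$ to $\A_1\times\A_1$ is a sum of Tate twists of the systems $\VV_i\boxtimes\VV_i$ with $0\leq i\leq a$. These have no odd cohomology with compact support, since $H^*_c(\A_1,\VV_i)$ is concentrated in a single degree. Hence
\begin{equation}
\label{onto}
H^3_c(\M_2,\VV_{a,a})\longrightarrow H^3_c(\A_2,\VV_{a,a})
\end{equation}
is surjective, and $M_f$ is a quotient of its source. The same mixed motives occur in genus $3$.

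\begin{proposition}
\label{genus3}
Let $\lambda_1>\lambda_2>\lambda_3\geq0$ with $|\lambda|$ even, and let $a$ be odd with $\lambda_3\leq a\leq\lambda_2$. For every cuspidal eigenform $f$ of weight $2a+4$, the non-split extension $M_f(a-\lambda_2)$ is a subquotient of $H^5_c(\hy,\VV_\lambda)$. In particular, this Galois representation is not semisimple if $\lambda_2\geq7$.
\end{proposition}

\begin{proof}
Let $\mathcal R\subset\A_3$ be the locus of products. The complement of the closed substack $\hy\cup\mathcal R$ of $\A_3$ consists of the Jacobians of smooth plane quartics. It is smooth of dimension six with affine coarse space, so it has no cohomology with compact support below degree six. We therefore have an exact sequence
\begin{equation}
\label{lefschetz}
H^4_c(\A_3,\VV_\lambda)\longrightarrow H^4_c(\mathcal R,\VV_\lambda)\longrightarrow H^5_c(\hy,\VV_\lambda).
\end{equation}

By the branching rule of \cite{WY}, the multiplicity space of $\VV_{a,a}$ in the pull-back of $\VV_\lambda$ to $\A_1\times\A_2$ is a Tate twist of $\VV_{\lambda_1-\lambda_2}\otimes\VV_{\lambda_3}$. So this pull-back has the direct summand $\VV_n\boxtimes\VV_{a,a}(a-\lambda_2)$, where $n=\lambda_1-\lambda_2+\lambda_3$. As $n$ is even and positive, $H^1_c(\A_1,\VV_n)$ has the trivial representation as a direct summand. Pull-back along the finite map $\A_1\times\A_2\to\mathcal R$, followed by projection, gives a map
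$$
r:H^4_c(\mathcal R,\VV_\lambda)\longrightarrow M_f(a-\lambda_2).
$$
It is surjective, because $\A_1\times\M_2$ is open in $\mathcal R$ and \eqref{onto} is surjective.

Let $I$ be the image of the first map in \eqref{lefschetz}. By \cite[Ch.~VI]{FC}, every Hodge--Tate weight of $H^4_c(\A_3,\VV_\lambda)$ is the sum of a subset of $\{\lambda_1+3,\lambda_2+2,\lambda_3+1\}$. Since $\lambda_2>\lambda_3$, the number $\lambda_2+1$ is not such a sum. On the other hand, Theorem \ref{main} shows that every non-zero subrepresentation of $M_f(a-\lambda_2)$ contains $L(-\lambda_2-1)$. Hence $r(I)=0$, and $M_f(a-\lambda_2)$ is a quotient of a subspace of $H^5_c(\hy,\VV_\lambda)$.

If $\lambda_2\geq7$, take for $a$ the odd one of $\lambda_2$ and $\lambda_2-1$. Then $2a+4\geq18$, so an eigenform $f$ exists.
\end{proof}

For example, the cusp form of weight $18$ gives a non-split extension in $H^5_c(\hy,\VV_{9,7,0})$. Extensions of this kind are invisible to the motivic Euler characteristic studied in \cite{BG}.

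\textbf{Tautological classes.} Let $R^*(\Mb_{2,n})$ be the tautological subring of the rational Chow ring of the moduli space of stable $n$-pointed curves of genus $2$. For $a=7$, the class $\kappa_f$ is identified in \cite[Theorem 1.6]{CKP} with the Abel--Jacobi class of an explicit tautological cycle. The same idea gives the following consequence of Theorem \ref{main} in all weights.

\begin{proposition}
\label{taut}
For every odd $a$, the kernel of the cycle class map
$$
R^{a+2}(\Mb_{2,2a})\longrightarrow H^{2a+4}(\Mb_{2,2a})
$$
has dimension at least $\dim S_{2a+4}(\mathrm{SL}(2,\ZZ))$.
\end{proposition}

\begin{proof}
Put $m=a+2$ and $\overline Y=\Mb_{2,2a}$. Let $Y$ be the locus of curves of compact type and $\Delta$ its complement, which is the image of $\Mb_{1,2a+2}$. The map $Y\to\A_2$ is proper, and over $\M_2$ the system $\VV_{a,a}$ is a summand of its $2a$-th direct image. We apply the decomposition theorem, with the splitting determined by a relatively ample class defined over $\QQ$. It shows that $H^3(\A_2,\VV_{a,a})$ is a direct summand of the Galois representation $H^{2m-1}(Y)$. Hence the sum over all $f$ of the extensions \eqref{dual} is a direct summand of $(W_{2m}H^{2m-1}(Y))(m)$, where $W_\bullet$ is the weight filtration.

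Consider the exact sequence
$$
H^{2m-1}(\overline Y)\longrightarrow H^{2m-1}(Y)\longrightarrow H^{2m}_\Delta(\overline Y)\longrightarrow H^{2m}(\overline Y).
$$
The part of weight $2m$ of the third term is the image of $H^{2m-2}(\Mb_{1,2a+2})(-1)$, which is spanned by classes of strata \cite{Pe2}. Let $K$ be the space of rational combinations of strata of codimension $m$ in $\overline Y$ that are supported on $\Delta$ and homologically trivial on $\overline Y$. Then $K\otimes L$ surjects onto $(\mathrm{gr}^W_{2m}H^{2m-1}(Y))(m)$.

The coboundary of the class of $\gamma\in K$ in this quotient is the image of the Abel--Jacobi class of $\gamma$, which depends only on the rational equivalence class of $\gamma$; see \cite[\S9]{Ja}. So the Abel--Jacobi map, followed by projection, sends $K\otimes L$ onto $\bigoplus_fL\kappa_f$. By Theorem \ref{main} every $\kappa_f$ is non-zero, and the image of $K$ in the Chow group has at least the stated dimension.
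\end{proof}

\begin{thebibliography}{99}

\bibitem{AIP} F.~Andreatta, A.~Iovita, V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem{BC1} J.~Bella\"iche, G.~Chenevier, \emph{Formes non temp\'er\'ees pour $\mathrm U(3)$ et conjectures de Bloch--Kato}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem{BC2} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem{BB} T.~Berger, A.~Betina, \emph{On Siegel eigenvarieties at Saito--Kurokawa points}, arXiv:1902.05885.

\bibitem{BG} G.~Bini, G.~van der Geer, \emph{The Euler characteristic of local systems on the moduli of genus $3$ hyperelliptic curves}, Math. Ann. 332 (2005).

\bibitem{BE} C.~Breuil, M.~Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $\mathrm{GL}_2(\QQ_p)$ et compatibilit\'e local-global}, Ast\'erisque 331 (2010).

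\bibitem{Bu} K.~Buzzard, \emph{Eigenvarieties}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{CKP} S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton, J.~Schmitt, \emph{A new tautological relation on $\Mb_{2,14}$ in cohomology}, arXiv:2611.17536.

\bibitem{Co1} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

\bibitem{Co2} R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).

\bibitem{EZ} M.~Eichler, D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem{FG} C.~Faber, G.~van der Geer, \emph{Sur la cohomologie des syst\`emes locaux sur les espaces de modules des courbes de genre $2$ et des surfaces ab\'eliennes, I, II}, C. R. Math. Acad. Sci. Paris 338 (2004).

\bibitem{Fa} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

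\bibitem{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Ha1} G.~Harder, \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. 1562, Springer, 1993.

\bibitem{Ha2} G.~Harder, \emph{The Eisenstein motive for the cohomology of $\mathrm{GSp}_2(\ZZ)$}, in: Geometry and arithmetic, Eur. Math. Soc., 2012.

\bibitem{Ja} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem{Ka} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Ki} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).

\bibitem{La} K.-W.~Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. 23 (2016).

\bibitem{MT} C.~P.~Mok, F.~Tan, \emph{Overconvergent family of Siegel--Hilbert modular forms}, arXiv:1208.1093.

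\bibitem{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{Pe1} D.~Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem{Pe2} D.~Petersen, \emph{The structure of the tautological ring in genus one}, Duke Math. J. 163 (2014).

\bibitem{PS} V.~Pilloni, B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem{Ri} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\QQ(\mu_p)$}, Invent. Math. 34 (1976).

\bibitem{Sc} A.~J.~Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem{Sz} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{Se1} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).

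\bibitem{Se2} J.-P.~Serre, \emph{Valeurs propres des op\'erateurs de Hecke modulo $\ell$}, Ast\'erisque 24--25 (1975).

\bibitem{SU} C.~Skinner, E.~Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{Ta} R.~Taylor, \emph{Galois representations associated to Siegel modular forms of low weight}, Duke Math. J. 63 (1991).

\bibitem{TX} Y.~Tian, L.~Xiao, \emph{$p$-adic cohomology and classicality of overconvergent Hilbert modular forms}, Ast\'erisque 382 (2016).

\bibitem{Ur} E.~Urban, \emph{Sur les repr\'esentations $p$-adiques associ\'ees aux repr\'esentations cuspidales de $\mathrm{GSp}_{4/\QQ}$}, Ast\'erisque 302 (2005).

\bibitem{WY} N.~Wallach, O.~Yacobi, \emph{A multiplicity formula for tensor products of $\mathrm{SL}_2$ modules and an explicit $\mathrm{Sp}_{2n}$ to $\mathrm{Sp}_{2n-2}\times\mathrm{Sp}_2$ branching formula}, Contemp. Math. 490 (2009).

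\bibitem{We} R.~Weissauer, \emph{Four dimensional symplectic Galois representations}, Ast\'erisque 302 (2005).

\end{thebibliography}

\end{document}
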